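\documentclass[a4paper,12pt,reqno,oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ps}[2]{#1[\![#2]\!]}
\newcommand{\ls}[2]{#1(\!(#2)\!)}
\newcommand{\defterm}[1]{\textbf{#1}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
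\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Zilber--Pink away from the supersingular locus]{Zilber--Pink in a product of modular curves assuming one prime without supersingular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for a curve in $Y(1)^n$ over $\Qbar$ under a hypothesis at a single good prime: no point of the reduced curve has four supersingular coordinates. Nothing is assumed about degrees or about the boundary. The hypothesis holds for almost all images of any given curve with non-constant coordinates under integral affine substitutions. It also holds for every Hodge generic curve in $Y(1)^4$ which cannot be defined over a tower of quadratic extensions of~$\QQ$. The proof bounds the Galois orbits of unlikely intersections from above, by means of Serre--Tate theory and a form of Runge's method.
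\end{abstract}

\maketitle

\section{Introduction}

Identify the modular curve $Y(1)$ with the affine line by means of the $j$-invariant, and write $\Phi_M$ for the modular polynomial of level~$M$. A curve in $Y(1)^n$ is \defterm{Hodge generic} if no proper special subvariety contains it. For such curves, the \textbf{Zilber--Pink conjecture} reads as follows.

\begin{conjecture}\label{ZP}
Let $C\subset Y(1)^n$ be a Hodge generic irreducible curve over~$\Qbar$. Then only finitely many points of $C$ lie on special subvarieties of codimension at least~$2$.
\end{conjecture}

Habegger and Pila \cite[Theorem~1]{HP12} proved this for asymmetric curves, whose non-constant coordinates have distinct degrees with at most one repetition. Daw and Orr replaced asymmetry by a condition at the boundary.

\begin{theorem}\cite[Theorem~1.3]{DO}\label{DOthm}
Conjecture~\ref{ZP} holds if the closure of $C$ in $(\PP^1)^n$ contains $(\infty,\dotsc,\infty)$.
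\end{theorem}

Further boundary conditions were treated in \cite{Pap24} and \cite{DOP}, and Papas \cite{Pap26} has recently proved the conjecture for $n=3$ with no extra hypothesis. What is left of Conjecture~\ref{ZP} is a problem about curves in $Y(1)^4$. One has to show that such a curve has only finitely many points which satisfy
\begin{equation}\label{eqn:two}
\Phi_M(x_1,x_2)=\Phi_N(x_3,x_4)=0
\end{equation}
for some $M$ and~$N$. The theorems just quoted do not apply to a general curve whose four coordinates have the same degree.

In this article we \textbf{replace the condition at the boundary by a condition modulo one prime, which almost all curves satisfy}. For a prime $p$, put $k=\ov\FF_p$ and regard the ring of Witt vectors $W=W(k)$ as a subring of~$\CC_p$.

\begin{definition}
Let $C\subset Y(1)^4$ be an irreducible curve over $\Qbar$ with non-constant coordinates $f_1,\dotsc,f_4$. Let $X_0$ be its smooth projective model, and let $B\subset X_0$ be the set of points at which some $f_i$ equals $0$, $1728$ or~$\infty$. An embedding $\iota\colon\Qbar\to\CC_p$ with $p\geq5$ is \defterm{good} for $C$ if the base change of $X_0$ by $\iota$ has a smooth projective model $\cX_0$ over $W$ such that:
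\begin{enumerate}[(G1)]
\item each $f_i$ extends to a finite morphism $\cX_0\to\PP^1_W$;
\item the points of $B$ are $W$-rational and have distinct reductions;
\item for all $i\neq j$, the special fibre has a point outside the reduction of $B$ at which $f_i$ and $f_j$ are unramified and exactly one of them takes a supersingular value.
\end{enumerate}
We say that $C$ \defterm{avoids the supersingular locus} if, for at least one good embedding, the special fibre has no point at which $f_1,\dotsc,f_4$ are all supersingular. A curve in $Y(1)^n$ avoids the supersingular locus if each of its projections to four non-constant coordinates does so. The embedding may depend on the projection.
\end{definition}

Goodness is no real restriction. If $C$ is Hodge generic, then every embedding into $\CC_p$ is good once $p$ is large enough (Lemma~\ref{almost-all-good}). Our main result is the following.

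\begin{theorem}\label{main}
Conjecture~\ref{ZP} holds for every curve which avoids the supersingular locus.
\end{theorem}

For a given curve and a given prime, the hypothesis can be tested by a finite computation. We verify it in two general situations. The first shows that it is satisfied by almost all curves in a natural sense.

\begin{corollary}\label{density}
Let $n\geq4$ and let $C\subset Y(1)^n$ be any irreducible curve over $\Qbar$ with non-constant coordinates. For $a,b\in\ZZ^n$, let $C_{a,b}$ be the image of $C$ under $(x_i)\mapsto(a_ix_i+b_i)$. Then $C_{a,b}$ is a Hodge generic curve which satisfies Conjecture~\ref{ZP}, for all but $O(T^{2n-1/2}(\log T)^3)$ of the pairs $(a,b)$ with entries in $[-T,T]$.
\end{corollary}

These substitutions change neither the degrees nor the poles of the coordinates. So if $C$ is not asymmetric and its closure misses $(\infty,\dotsc,\infty)$, the same is true of all the curves in the corollary.

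The second situation involves only the field of definition. Transcendence of the field of definition is known to help in Zilber--Pink problems \cite{Pil17,AEF}. In $Y(1)^4$, it turns out that a cube root is enough.

\begin{corollary}\label{field}
Conjecture~\ref{ZP} holds for every curve in $Y(1)^4$ which cannot be defined over a tower of quadratic extensions of~$\QQ$. It also holds for every curve in $Y(1)^n$ all of whose projections to four non-constant coordinates have this property.
\end{corollary}

\begin{corollary}\label{example}
Let $C\subset Y(1)^4$ be a geometrically irreducible Hodge generic curve over $\QQ$ with non-constant coordinates. Then $C$ has only finitely many points such that, for some $M$ and $N$,
\[ \Phi_M(x_1+\sqrt[3]{2},\,x_2)=\Phi_N(x_3,x_4)=0. \]
\end{corollary}

\begin{proof}
A curve with non-constant coordinates in an affine space of dimension at least $2$ is not stable under a non-zero translation in the first coordinate. Applied to $C$, this shows that $C'=C+(\sqrt[3]2,0,0,0)$ has field of definition $\QQ(\sqrt[3]2)$. Applied to the plane projections of $C$, it shows that no projection of $C'$ to $(x_1,x_j)$ is defined over $\QQ$, so none is a modular curve. Thus $C'$ is Hodge generic and Corollary~\ref{field} applies.
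\end{proof}

\subsection{Upper bounds for Galois orbits}\label{subsec:bounds}

The known cases of Conjecture~\ref{ZP} rest on lower bounds for the Galois orbits of unlikely intersections. We show instead that \textbf{these orbits have bounded size}.

Let $C\subset Y(1)^4$ be a Hodge generic curve with non-constant coordinates, geometrically irreducible over a number field~$K$. Let $\Sigma(M,N)$ be the set of points of $C(\Qbar)$ which satisfy \eqref{eqn:two} and have no CM coordinate, and let $\Sigma$ be the union of these sets. Call a point \defterm{supersingular at $\iota$} if all four of its coordinates have supersingular reduction under~$\iota$. Write $d(M)$ for the number of positive divisors of~$M$.

The first step is local.

\begin{theorem}\label{local}
Let $\iota$ be a good embedding for~$C$.
\begin{enumerate}[(i)]
\item The image of $\Sigma$ under reduction to $(\PP^1)^4(k)$ is finite.
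\item The number of points of $\Sigma(M,N)$ which are not supersingular at $\iota$ is $O(d(M)+d(N))$, with a constant depending only on $C$ and~$\iota$.
\end{enumerate}
\end{theorem}

The second step is global, and gives an inequality in the other direction.

\begin{theorem}\label{global}
There is a constant $c$, depending only on $C$, with the following property. If $s\in\Sigma(M,N)$, then each of $M$ and $N$ is the product of an integer not exceeding $(2[K(s):K])^c$ and at most $c$ primes. In particular, for every $\epsilon>0$,
\[ d(M)+d(N)\ll_\epsilon[K(s):K]^\epsilon. \]
\end{theorem}

All conjugates of $s$ over $K$ lie in the same set $\Sigma(M,N)$. If none of them is supersingular at $\iota$, the two theorems therefore bound $[K(s):K]$. A theorem of Cadoret and Tamagawa \cite{CT13} shows that $\Sigma$ has finitely many points of bounded degree. More generally, we obtain the following statement, in which $C$ need not avoid the supersingular locus.

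\begin{theorem}\label{all-curves}
Let $\iota$ be a good embedding for $C$ and let $\delta>0$. Only finitely many $s\in\Sigma$ have at least $[K(s):K]^\delta$ conjugates over $K$ which are not supersingular at~$\iota$.
\end{theorem}

\subsection{Comparison with previous methods}

The proofs of Theorems \ref{local}--\ref{all-curves} use neither G-functions nor o-minimal point counting. Those methods enter Theorem~\ref{main} only through the results of \cite{HP12}, \cite{DO} and \cite{Pap26} on intersections of other types.

Theorem~\ref{local} is modelled on the $p$-adic approach to the Manin--Mumford conjecture. There, unramified points are controlled by a calculation modulo $p^2$, following Raynaud \cite{Ray83} and Buium \cite{Bui96}, and ramification is bounded separately, following Coleman \cite{Col87}. Buium and Poonen \cite{BP09} used such ideas on modular curves. Dogra and Pandit \cite{DP26} used them to bound the reduction of the Zilber--Pink locus of a curve in an abelian variety, which is the analogue of Theorem~\ref{local}(i). Our bound for ramification uses Dwork's idea of passing to a generic disc \cite{DGS94}.

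Theorem~\ref{global} begins with an identity (Lemma~\ref{runge}) which is a form of Runge's method on $X_0(e)$, in the spirit of Bilu and Parent \cite{BP11}. It says that each small divisor $e$ of $M$ singles out a set of places which carries roughly a fraction $1/e$ of the height of~$s$. The second isogeny shows that the local contributions to the height come in boundedly many sizes, and this limits the divisors.

\subsection{Limitations}

We do not prove Conjecture~\ref{ZP} in full. Between two ordinary elliptic curves over $k$ there are $O(d(M))$ isogenies of degree~$M$. Between two supersingular curves there are about $M$ of them, so our count fails at a point with four supersingular coordinates.

Heuristically, the expected number of such points on the reduction of a fixed curve is $p^{-1+o(1)}$, apart from reductions of CM points of the curve. We therefore expect every Hodge generic curve to avoid the supersingular locus, but we cannot prove this. In particular, Theorem~\ref{main} does not formally contain Theorem~\ref{DOthm}. Our results also give no effective height bound, because \cite{CT13} depends on Faltings's theorem.

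\subsection{Structure of the paper}

Section~\ref{sec:prelim} contains notation and two elementary lemmas. Section~\ref{sec:families} collects facts about the Legendre family and applies them to~$C$. Theorem~\ref{global} is proved in Section~\ref{sec:global} and Theorem~\ref{local} in Section~\ref{sec:local}. The remaining results are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Heights and isogenies}

For a place $w$ of a number field $L$, we write $\CC_w$ for the corresponding field $\CC$ or $\CC_p$, with its standard absolute value. We put $n_w=[L_w:\QQ_w]/[L:\QQ]$. The height of $y\in L$ is $h(y)=\sum_wn_w\log^+\abs{y}_w$.

Let $E$ and $E'$ be elliptic curves over $L$ which are isogenous over~$\Qbar$. By the isogeny theorem of Masser and W\"ustholz, in the form \cite[Th\'eor\`eme~1.4]{GR14}, and the comparison of heights in \cite[Proposition~2.1]{Sil86}, there is an isogeny $E\to E'$ of degree at most
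\begin{equation}\label{eqn:MW}
\bigl([L:\QQ]\max\{2,h(j(E))\}\bigr)^c,
\end{equation}
where $c$ is absolute. If $E$ does not have CM, then a cyclic isogeny generates $\Hom(E,E')$. Its degree then satisfies this bound, and its kernel is defined over~$L$.

If there is an isogeny $E\to E'$ of degree $e$, then by \cite[Theorem~1.1]{Paz19}
\begin{equation}\label{eqn:pazuki}
\abs{h(j(E))-h(j(E'))}\leq10+12\log e.
\end{equation}

\subsection{A gap principle}

\begin{lemma}\label{gap}
Let $G_1,\dotsc,G_n\in\ps{\CC_w}{x}$ have positive radii of convergence. There exist $\rho,c>0$ with the following property. For each $A\geq2$ there is a union of at most $c$ intervals, each of length at most $c\log A$, which contains $\log\abs{t}$ whenever $0<\abs t\leq\rho$ and $t$ is a zero of a non-zero series $\sum m_iG_i$ with $m_i\in\ZZ\cap[-A,A]$.
\end{lemma}

\begin{proof}
First let $a\colon\ZZ^n\to\CC_w$ be a homomorphism. We claim that the finite values of $\log\abs{a(m)}$, for $m\in\ZZ^n\cap[-A,A]^n$, are covered by $n$ intervals of length $\log(n\Delta^2)$, where $\Delta=n!A^n$. If not, there are vectors $m^{(0)},\dotsc,m^{(n)}$ in this box with
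\[ 0<\abs{a(m^{(i+1)})}<\abs{a(m^{(i)})}/n\Delta^2. \]
By Cramer's rule they satisfy a non-trivial relation $\sum b_im^{(i)}=0$ with $b_i\in\ZZ\cap[-\Delta,\Delta]$. The non-zero $b_i$ have $\Delta^{-1}\leq\abs{b_i}_w\leq\Delta$. So the first non-zero term of $\sum b_ia(m^{(i)})$ is larger than the sum of the others, which is absurd.

Now let $V$ be the $\CC_w$-span of the $G_i$, and write $a_i(G)$ for the coefficient of $x^i$ in~$G$. For some $r$, the function $\max_{i<r}\abs{a_i(G)}$ is a norm on~$V$. Hence, if $\rho\leq1$ is small enough, all $G\in V$ and $\abs t\leq\rho$ satisfy
\[ \Bigl|G(t)-\sum_{i<r}a_i(G)t^i\Bigr|\leq\tfrac12\max_{i<r}\abs{a_i(G)}\,\abs t^{r-1}\leq\tfrac12\max_{i<r}\abs{a_i(G)t^i}. \]
Suppose that $G\neq0$, $t\neq0$ and $G(t)=0$. Then the two largest of the terms $\abs{a_i(G)t^i}$ with $i<r$ differ by a factor of at most $2r$. Thus, for some $i\neq j$ less than $r$,
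\[ \log\abs t=\frac{\log\abs{a_i(G)}-\log\abs{a_j(G)}}{j-i}+O(1). \]
The lemma follows by applying the claim to $a_0,\dotsc,a_{r-1}$.
\end{proof}

\subsection{The $p$-adic logarithm}

\begin{lemma}\label{log}
Let $p$ be odd and let $\Omega$ be a complete valued extension of~$\CC_p$. Let $\xi$ be a root of unity of order $p^{j+1}$, and let $r\in\Omega$ be a unit whose residue $\bar r$ is not in~$\FF_p$. Then
\[ \log(1+r(\xi-1))=p^{-j}(\xi-1)^{p^j}u, \]
where $u$ is a unit with residue $(\bar r-\bar r^p)^{p^j}$. In particular, this logarithm has absolute value $p^{j-1/(p-1)}$.
\end{lemma}

\begin{proof}
Suppose that $\abs y=\abs{\xi-1}$. In the series for $\log(1+y)$, the terms $y^{p^j}/p^j$ and $y^{p^{j+1}}/p^{j+1}$ have absolute value $p^{j-1/(p-1)}$, and all other terms are strictly smaller. For $y=\xi-1$ the sum is zero, so the ratio of these two terms has residue~$-1$. Now take $y=r(\xi-1)$.
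\end{proof}

\section{Families of elliptic curves}\label{sec:families}

\subsection{The Legendre family}

Let $E_\lambda$ be the curve $y^2=t(t-1)(t-\lambda)$, with differential $\omega=dt/2y$ and $j$-invariant $j(\lambda)$. The periods of $\omega$ satisfy
\begin{equation}\label{eqn:PF}
\lambda(1-\lambda)\frac{d^2w}{d\lambda^2}+(1-2\lambda)\frac{dw}{d\lambda}-\frac w4=0.
\end{equation}
In characteristic $p\geq5$, the supersingular values of $\lambda$ are the roots of
\[ H_p(\lambda)=\sum_{i=0}^{(p-1)/2}\binom{(p-1)/2}{i}^2\lambda^i. \]
These roots are simple and different from $0$ and $1$, and $H_p$ satisfies \eqref{eqn:PF} modulo $p$ \cite[V.4]{Sil09}.

Let $\lambda\in\ls{\CC_w}{x}$ be non-constant, and write the pullback of \eqref{eqn:PF} as $w''+aw'+bw=0$. A \defterm{period ratio} for $\lambda$ is a non-constant element of $\ls{\CC_w}{x}(\log x)$ whose Schwarzian derivative is
\begin{equation}\label{eqn:schwarz}
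R=2b-a'-a^2/2.
\end{equation}
The quotient of two independent solutions is a period ratio, and any two period ratios differ by a M\"obius transformation over~$\CC_w$.

The Tate parameter is the series $q=j^{-1}+744j^{-2}+\dotsb\in\ps{\ZZ}{1/j}$. If $j(\lambda)$ has a pole at $x=0$, or if $w$ is finite and $\abs{j(\lambda(0))}>1$, then $\log q$ is a period ratio. Indeed, the required equation follows by the chain rule from an identity in $\ls{\QQ}{1/j}$, which can be checked over~$\CC$.

\subsection{Deformations in residue characteristic $p$}\label{subsec:deformations}

Put $F=W[1/p]$. We use the following form of the comparison theorem of Berthelot and Ogus \cite{BO83,Ogu84}, which is valid for every~$p$.

\begin{theorem}\label{BO}
Let $\cO$ be the valuation ring of a finite extension of $F$, and let $E$ be an elliptic curve over $\ps{\cO}{x}$ with closed fibre~$\ov E$. The Gauss--Manin connection has a horizontal trivialisation on the open unit disc, which identifies $H^1_{\mathrm{dR}}(E_t/\CC_p)$ with $H^1_{\mathrm{cris}}(\ov E)\otimes\CC_p$ for all $t\in\ov F$ with $\abs t<1$. Under these identifications, an isogeny between fibres of two such families acts through its reduction.
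\end{theorem}

Now let $p\geq5$. Let $k'$ be an algebraically closed field of characteristic $p$, and let $\bar\lambda\in k'\setminus\{0,1\}$ be ordinary. The completed local ring of the $\lambda$-line over $W(k')$ at $\bar\lambda$ is the universal deformation ring of $E_{\bar\lambda}$. A choice of generator of the $p$-adic Tate module determines a Serre--Tate parameter $q$ in this ring, congruent to $1$ modulo the maximal ideal. We need the following properties \cite[Theorems 2.1, 3.7.1, 4.3.1 and Lemma~4.1.2]{Kat81}.
\begin{enumerate}[(S1)]
\item An isogeny of ordinary curves over $k'$ determines non-zero $a,b\in\ZZ_p$. If it lifts to deformations with parameters $q_1$ and $q_2$, then $q_1^a=q_2^b$.
\item The de Rham cohomology of the universal deformation has a basis $\omega_\can,\eta$ with cup product $\pm1$, such that $\nabla\omega_\can=\eta\otimes dq/q$ and $\nabla\eta=0$. Here $\omega_\can=u\omega$ for a unit $u$, and the Hasse invariant with respect to $\omega_\can$ is~$1$.
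\item Dividing by the canonical subgroup defines a lift of Frobenius on the ordinary locus of the $p$-adic formal $\lambda$-line. It is semilinear over $W(k')$ and sends $q$ to~$q^p$.
\end{enumerate}
The cup product of $\omega$ and $\nabla\omega$ is a $\ZZ[1/2]^\times$-multiple of $d\lambda/\lambda(1-\lambda)$, and $u^{p-1}\equiv\pm H_p$. So (S2) gives
\begin{equation}\label{eqn:dlogq}
\Bigl(\frac{dq}q\Bigr)^{p-1}\equiv H_p(\lambda)^2\Bigl(\frac{d\lambda}{\lambda(1-\lambda)}\Bigr)^{p-1}\pmod p.
\end{equation}

The Tate parameter satisfies the same congruence. At $\lambda=0$ we have $dq/q=2\,d\lambda/\lambda(1-\lambda)\mathsf F^2$, where $\mathsf F={}_2F_1(\frac12,\frac12;1;\lambda)$, and $\mathsf F\equiv H_p\mathsf F^p$ modulo~$p$. The other two cusps follow because both sides of \eqref{eqn:dlogq} are invariant under $\lambda\mapsto1-\lambda$ and $\lambda\mapsto1/\lambda$.

\subsection{The Legendre cover of $C$}\label{subsec:cover}

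From here until the end of Section~\ref{sec:local}, $C$ is as in Section~\ref{subsec:bounds}. Let $X$ be the smooth projective curve obtained from $X_0$ by adjoining functions $\lambda_1,\dotsc,\lambda_4$ with $j(\lambda_i)=f_i$, and put $E_i=E_{\lambda_i}$. Enlarging $K$ does not affect Theorems \ref{local} and~\ref{global}. We may therefore assume that $X$, the $\lambda_i$ and all points above $B$ are defined over~$K$.

Let $\cS(M,N)$ and $\cS$ be the preimages of $\Sigma(M,N)$ and $\Sigma$ in $X(\Qbar)$. Since the cover has fixed degree, it is enough to prove the two theorems for these sets.

The families $E_i$ are non-isotrivial and pairwise non-isogenous over the geometric generic point. By Andr\'e's normal monodromy theorem \cite{And92}, their joint monodromy group is Zariski dense in $\SL_2^4$, for every complex embedding of~$K$ (see the proof of \cite[Lemma~5.9]{DO}). We need two consequences.

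\begin{lemma}\label{independence}
Let $v$ be a place of $K$ and let $x\in K(X)$ be a local parameter at a point of $X(K)$. Any period ratios $\tau_1,\dotsc,\tau_4\in\ls{\CC_v}{x}(\log x)$ for $\lambda_1,\dotsc,\lambda_4$ are algebraically independent over~$\CC_v$.
\end{lemma}

\begin{proof}
Choose an abstract isomorphism $\CC_v\cong\CC$. After M\"obius transformations, the $\tau_i$ are the expansions of lifts of the $f_i$ to the upper half-plane. The Zariski closure of the image of $(\tau_1,\dotsc,\tau_4)$ in $(\PP^1)^4$ is stable under monodromy, and hence under $\SL_2^4$. This group acts transitively.
\end{proof}

\begin{lemma}\label{bounded-degree}
For each $D$, only finitely many $s\in\cS$ have $[K(s):K]\leq D$.
\end{lemma}

\begin{proof}
We use \cite[Theorem~1.1]{CT13} (see \cite{EHK12} for related results). Consider an $\ell$-adic representation of the \'etale fundamental group of a smooth geometrically connected curve over a number field. Suppose that the image of the geometric fundamental group has perfect Lie algebra. The theorem states that, for all but finitely many closed points of degree at most $D$, the Galois image at the point is open in the whole image.

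Apply this to $T_\ell E_1\oplus T_\ell E_2$. The geometric Lie algebra is an ideal of $\mathfrak{sl}_2^2$, by Zariski density, and both of its projections are non-zero. So it equals $\mathfrak{sl}_2^2$, which is perfect and of dimension~$6$. At a point of $\cS$ the two fibres are isogenous, so the Galois image has dimension at most~$4$.
\end{proof}

\subsection{Good embeddings}

\begin{lemma}\label{almost-all-good}
If $p$ is large enough, then every embedding $\Qbar\to\CC_p$ is good for~$C$.
\end{lemma}

\begin{proof}
For large $p$, conditions (G1) and (G2) follow by spreading out. So does the existence of a smooth reduction $\ov X$ of $X$ which is \'etale over the reduction of $X_0$ away from $B$, and on which the $\lambda_i$ are separable. Fix a non-constant $x\in K(X)$, and let $a_i,R_i\in K(X)$ be attached to $\lambda_i$ as in \eqref{eqn:schwarz}. By Lemma~\ref{independence} the $R_i$ are distinct, so their reductions are distinct for large~$p$.

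Since $H_p$ satisfies \eqref{eqn:PF}, the functions
\[ y_i=\frac{(H_p\circ\lambda_i)'}{H_p\circ\lambda_i}+\frac{a_i}2\in k(\ov X) \]
satisfy $y_i'+y_i^2=-R_i/2$. Each has at least $(p-1)/2-O(1)$ poles, where constants are now independent of~$p$.

Suppose that (G3) fails for $i$ and~$j$. Then the divisor of $H_p(\lambda_i)/H_p(\lambda_j)$ is supported on $O(1)$ points, so $z=y_i-y_j$ has degree $O(1)$. We have
\[ z'+z(2y_i-z)=(R_j-R_i)/2\neq0. \]
Hence $z\neq0$, and $y_i$ has degree $O(1)$. This bounds~$p$.
\end{proof}

\begin{lemma}\label{model}
Let $\iota$ be good. The base change of $X$ by $\iota$ has a smooth projective model $\cX$ over $W$, with special fibre $\ov X$, which has the following properties.
\begin{enumerate}[(i)]
\item The $\lambda_i$ extend to finite morphisms $\cX\to\PP^1_W$. The points above $B$ are $W$-rational and have distinct reductions.
\item Let $x\in k(\ov X)$ be a separating element. In any extension of $k(\ov X)$, choose $\kappa_1,\dotsc,\kappa_4$ with
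\[ \kappa_i^{p-1}=H_p(\lambda_i)^2\Bigl(\frac{d\lambda_i/dx}{\lambda_i(1-\lambda_i)}\Bigr)^{p-1}. \]
Then $\kappa_1,\dotsc,\kappa_4$ are linearly independent over~$\FF_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\ZZ[1/6]$, the $\lambda$-line is a Galois cover of the $j$-line of degree $6$, \'etale outside $0$, $1728$ and~$\infty$. Pull it back by each of the $f_i$, and take the fibre product. By (G1) and (G2), this gives an \'etale cover of the complement in $\cX_0$ of the disjoint sections~$B$. Its connected components are Galois of degree prime to~$p$.

By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the normalisation of $\cX_0$ in any component is obtained, \'etale locally, by extracting a root of a local equation for~$B$. It is therefore smooth over $W$, and the preimage of $B$ is supported on disjoint sections. One of these normalisations is a model of~$X$. This proves~(i).

By (G3), each $\kappa_i$ is non-zero, and for $i\neq j$ the function $(\kappa_i/\kappa_j)^{p-1}$ has order $\pm2$ at some point of~$\ov X$. As $p\geq5$, it follows that $\kappa_i/\kappa_j\notin k(\ov X)$. So the $\kappa_i$ are eigenvectors, with distinct characters, for the Galois group of the Kummer extension which they generate. This proves~(ii).
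\end{proof}

Each $\kappa_i$ is unique up to a factor in $\FF_p^\times$. By \eqref{eqn:dlogq}, it is the reduction of the logarithmic derivative of a Serre--Tate or Tate parameter of~$E_i$, again up to such a factor.

\section{Divisors of the isogeny degrees}\label{sec:global}

In this section we prove Theorem~\ref{global}. By symmetry it is enough to treat~$M$. For $s\in\cS(M,N)$, put
\[ L=K(s),\qquad D=[L:K],\qquad h=h(f_1(s)),\qquad\Xi=D\max\{2,h\}. \]
All constants in this section are independent of $s$, $M$ and~$N$. Since $h(f_3(s))\ll h+1$, the estimate \eqref{eqn:MW} gives
\begin{equation}\label{eqn:MN}
M,N\leq\Xi^{O(1)}.
\end{equation}

\subsection{An identity of Runge type}

Let $G\subset E_{1,s}$ be the kernel of the cyclic isogeny to $E_{2,s}$. For $e\mid M$, let $G_e$ be its subgroup of order~$e$. For a place $w$ of $L$, put $Y_w=\log^+\abs{f_1(s)}_w$, so that $h=\sum_wn_wY_w$.

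If $w$ is archimedean, write $E_{1,s}(\CC_w)=\CC_w^\times/q^\ZZ$, where $q=\exp(2\pi i\tau)$ and $\tau$ is in the standard fundamental domain. If $w$ is finite and $Y_w>0$, use the Tate uniformisation to write $E_{1,s}(\CC_w)$ in the same form. In both cases, let $m_w$ be the number of points of $G$ which are images of roots of unity. At the remaining places put $m_w=1$. Let $\psi(e)=e\prod_{\ell\mid e}(1+1/\ell)$, the product being over primes.

\begin{lemma}\label{runge}
For every divisor $e$ of $M$,
\[ \sum_{w\,:\,e\mid m_w}n_wY_w=\frac h{\psi(e)}+O(1). \]
\end{lemma}

\begin{proof}
Consider a place with a uniformisation as above, and put $g=\gcd(e,m_w)$. The preimage of $G_e$ in $\CC_w^\times$ has torsion subgroup of order~$g$. Its image under the $g$-th power map is an infinite cyclic group $q_e^\ZZ$ which contains $q^{g\ZZ}$ with index $e/g$. Thus
\begin{equation}\label{eqn:qe}
(E_{1,s}/G_e)(\CC_w)\cong\CC_w^\times/q_e^\ZZ,\qquad q_e^{e/g}=q^g.
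\end{equation}
At a finite place it follows that
\begin{equation}\label{eqn:local-height}
\log^+\abs{j(E_{1,s}/G_e)}_w=\frac{\gcd(e,m_w)^2}e\,Y_w.
\end{equation}
This also holds at finite places with $Y_w=0$, because potentially good reduction is preserved by isogenies. On the upper half-plane we have $\log^+\abs{j(\tau)}=2\pi\operatorname{Im}\tau+O(1+1/\operatorname{Im}\tau)$. So at archimedean places \eqref{eqn:local-height} holds up to an error $O(e)$.

The invariant $j(E_{1,s}/G_e)$ lies in~$L$. Summing over $w$ and using \eqref{eqn:pazuki}, we get
\[ \sum_wn_wY_w\gcd(e,m_w)^2=eh+O(e^2). \]
Put $J(e)=e^2\prod_{\ell\mid e}(1-\ell^{-2})$. Then $\gcd(e,m)^2$ is the sum of $J(e')$ over the common divisors $e'$ of $e$ and~$m$. By M\"obius inversion,
\[ J(e)\sum_{w\,:\,e\mid m_w}n_wY_w=\varphi(e)h+O(e^2), \]
where $\varphi$ is Euler's function. Finally, $J(e)=\varphi(e)\psi(e)\gg e^2$.
\end{proof}

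\subsection{Sizes of the local heights}

\begin{lemma}\label{few-m}
There is a finite set $S$ of places of $K$, independent of $s$ and containing the archimedean places, such that $m_w$ takes only $O(1)$ values at the places $w$ not above~$S$.
\end{lemma}

\begin{proof}
Fix a non-zero polynomial relation between $f_1$ and $f_2$ over $K$, and choose $S$ so that its non-zero coefficients are units outside~$S$. Let $w$ be a place not above $S$ with $Y_w>0$. Two distinct monomials $f_1^af_2^b$ and $f_1^{a'}f_2^{b'}$ of the relation must have the same $w$-adic size at~$s$. By \eqref{eqn:local-height} with $e=M$, we have $(a-a')+(b-b')m_w^2/M=0$. So $m_w^2/M$ lies in a fixed finite set.
\end{proof}

The next proposition is where the second isogeny is used.

\begin{proposition}\label{windows}
Fix a place $v$ of~$K$. For each $s\in\cS$, the numbers $Y_w$ with $w\mid v$ lie in a union of $O(1)$ intervals of length $O(\log\Xi)$.
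\end{proposition}

\begin{proof}
Embed $K$ in~$\CC_v$. Each $w$ corresponds to a conjugate $s'\in X(\CC_v)$ of~$s$. If $s'$ lies outside fixed small discs around the poles of $f_1$, then $Y_w=O(1)$. So fix a pole $P$ of $f_1$ and a local parameter $x\in K(X)$ at $P$, and consider the conjugates in a disc about~$P$. We shall shrink this disc several times, independently of~$s$. Let $e_i\geq0$ be the order of the pole of $f_i$ at~$P$. Then $e_1>0$ and
\begin{equation}\label{eqn:Yx}
Y_w=-e_1\log\abs{x(s')}+O(1).
\end{equation}

\emph{Step 1: equations for the isogenies.} Use the principal branch of the logarithm if $v$ is archimedean, and the Iwasawa logarithm otherwise. We claim that, unless the disc contains no such $s'$, there are period ratios
\[ \tau_i=e_i\log x+g_i(x),\qquad g_i\in\ps{\CC_v}{x}\text{ convergent on the disc}, \]
and a finite list of $2\times2$ matrices over $\CC_v$, all independent of $s$, such that
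\begin{equation}\label{eqn:gamma}
\tau_2(s')=\gamma\,\tau_1(s'),\qquad\tau_4(s')=\gamma'\tau_3(s').
\end{equation}
Here $\gamma$ and $\gamma'$ are invertible, and they are $\ZZ$-linear combinations of the matrices in the list with coefficients bounded by $\Xi^{O(1)}$.

If $v$ is archimedean, take $\tau_i$ to be $2\pi\sqrt{-1}$ times a lift of $f_i$ to the upper half-plane. At $s'$, these lifts have bounded real parts, and their imaginary parts lie between a positive constant and $O(\Xi)$. They are related in pairs by integer matrices of determinants $M$ and~$N$. The entries of these matrices are $O(\Xi\max\{M,N\}^{1/2})$, so the claim follows from \eqref{eqn:MN}.

If $v$ is finite, we treat each pair separately; take $(3,4)$, say. After shrinking the disc, each of the conditions $\abs{f_3}_v>1$ and $\abs{f_4}_v>1$ holds either everywhere or nowhere on it. If just one of them holds, there are no isogenous fibres.

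If both hold, let $\tau_3$ and $\tau_4$ be the logarithms of the Tate parameters. By \eqref{eqn:qe}, applied to this pair, we can take $\gamma'$ to be a diagonal integer matrix of determinant~$N$.

If neither holds, then after a finite extension of scalars and a further shrinking of the disc, $E_3$ and $E_4$ are families as in Theorem~\ref{BO}. For $i=3,4$, let $\tau_i$ be the coordinate of the Hodge line in a horizontal basis, chosen so that $\tau_i$ is finite on the disc. Then $\gamma'$ is the matrix, on crystalline cohomology, of an isogeny of degree $N$ between the closed fibres. The homomorphisms between these fibres form a fixed lattice on which the degree is a positive definite quadratic form. So the coefficients of $\gamma'$ are $O(N^{1/2})$, and the claim is proved.

\emph{Step 2: elimination of $\log x$.} For $i=2,3,4$, put $u_i=e_1\tau_i-e_i\tau_1$. These are convergent power series, and they are algebraically independent by Lemma~\ref{independence}. Clear denominators in \eqref{eqn:gamma} and make the linear change of variables from $(\tau_1,\dotsc,\tau_4)$ to $(\tau_1,u_2,u_3,u_4)$. We obtain two polynomials of degree at most~$2$. They are coprime, because before the change of variables they involved disjoint sets of variables.

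Let $\Theta(U_2,U_3,U_4)$ be their resultant with respect to $\tau_1$. (If one of them does not involve $\tau_1$, take that polynomial instead.) Then $\Theta\neq0$, so $\Theta(u_2,u_3,u_4)$ is a non-zero power series. It vanishes at $x(s')\neq0$, and it is a $\ZZ$-linear combination of a fixed finite list of convergent series, with coefficients bounded by $\Xi^{O(1)}$. The proposition now follows from Lemma~\ref{gap} and \eqref{eqn:Yx}.
\end{proof}

\subsection{Proof of Theorem~\ref{global}}

Let $c_0$ be a large constant. If $h\leq(2D)^{c_0}$, then $M\leq(2D)^{O(1)}$ by \eqref{eqn:MN} and there is nothing more to prove. So assume that $h>(2D)^{c_0}$. In particular $h$ is large and $\Xi\leq h^2$.

Discard the places with $Y_w=0$, and the places above $S$ with $Y_w\leq h^{1/2}$. Together they contribute $O(h^{1/2})$ to~$h$. By Lemma~\ref{few-m} and Proposition~\ref{windows}, the remaining places fall into at most $r=O(1)$ classes $\cV$, each of one of two kinds:
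\begin{enumerate}[(a)]
\item $m_w$ is constant on $\cV$;
\item $\cV$ lies above a single place of $S$, and the $Y_w$ for $w\in\cV$ differ by factors of at most~$2$.
\end{enumerate}
Put $h_\cV=\sum_{w\in\cV}n_wY_w$. The contribution of $\cV$ to the sum in Lemma~\ref{runge} is either zero or lies between $h_\cV/2[L:\QQ]$ and~$h_\cV$. In case (a) this is clear. In case (b) it holds because $n_w\geq1/[L:\QQ]$ and $\sum_{w\in\cV}n_w\leq1$.

Let $e$ be a divisor of $M$ with $e\leq h^{1/5}$. Then $h/\psi(e)\geq h^{3/5}$, so the contributions of the classes add up to between $h/2\psi(e)$ and $2h/\psi(e)$. The class $\cV$ with the largest contribution therefore satisfies
\[ \frac{h_\cV}{4[L:\QQ]}\leq\frac h{\psi(e)}\leq2rh_\cV. \]
Hence, for all such $e$, the number $\log\psi(e)$ lies in a set $I\subset\RR$ which is a union of at most $r$ intervals, of total length at most $c_1\log2D$. The constants $r$ and $c_1$ do not depend on~$c_0$.

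List the prime factors of $M$ with multiplicity as $\ell_1\leq\dotsb\leq\ell_m$, and put $M_i=\ell_1\dotsm\ell_i$. Let $t\geq0$ be the largest index with $M_t\leq h^{1/5}$. The sequence
\[ \log\psi(M_0)<\log\psi(M_1)<\dotsb<\log\psi(M_t) \]
lies in $I$, and its $i$-th step has length at least $\log\ell_i$. At most $r$ steps pass from one connected component of $I$ to another. The other steps have total length at most $c_1\log2D$. So $M_t$ is the product of an integer not exceeding $(2D)^{c_1}$ and at most $r$ primes.

If $t<m$, then $h^{1/5}<M_{t+1}\leq(2D)^{c_1}\ell_{t+1}^{r+1}$. We may assume that $c_0\geq10c_1$, and then $\ell_{t+1}\geq h^{1/10(r+1)}$. Since $M\leq h^{O(1)}$, this gives $m-t=O(1)$.

This proves the first assertion of the theorem. The second follows from the bounds $d(ab)\leq d(a)d(b)$ and $d(a)\ll_\epsilon a^\epsilon$. \qed

\section{Counting at a good prime}\label{sec:local}

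In this section we prove Theorem~\ref{local}. Fix a good embedding $\iota$ and the model $\cX$ from Lemma~\ref{model}, and use $\iota$ to regard $\cS$ as a subset of $\cX(\ov F)$. Constants may now depend on~$\iota$.

For $z\in\ov X(k)$, let $\cS_z$ be the set of points of $\cS$ which reduce to~$z$. Write the completed local ring of $\cX$ at $z$ as $\ps Wx$, with maximal ideal~$\fm$. If $\cS_z\neq\emptyset$, then $f_1(z)$ and $f_2(z)$ are both ordinary, both infinite or both supersingular. In the last case we say that the pair $(1,2)$ is supersingular at~$z$. The same applies to the pair $(3,4)$.

\subsection{Equations in a residue disc}

We say that $Q\in1+\fm$ is \defterm{of type $(1,2)$} if the reduction of $Q'/Q$ modulo $p$ is a non-zero $\FF_p$-linear combination of $\kappa_1$ and~$\kappa_2$. Type $(3,4)$ is defined in the same way.

\begin{lemma}\label{equations}
Suppose that $(1,2)$ is not supersingular at~$z$. For each $M$, there is a set of $O_z(d(M))$ series of type $(1,2)$ such that every $s\in\cS_z\cap\cS(M,N)$ satisfies $Q(s)\in\mu_{p^\infty}$ for some $Q$ in this set. In the ordinary case, each $Q$ has the form $q_1^{a_1}q_2^{a_2}$, where $q_i$ is a Serre--Tate parameter of $E_i$ and $(a_1,a_2)\in\ZZ_p^2$ is primitive. The same holds for $(3,4)$, with $N$ in place of~$M$.
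\end{lemma}

\begin{proof}
Suppose that $E_{1,z}$ and $E_{2,z}$ are ordinary and isogenous. Composition with a fixed isogeny $E_{2,z}\to E_{1,z}$, of degree $M_0$ say, maps the isogenies of degree $M$ injectively to integers of norm $MM_0$ in an imaginary quadratic field. So there are $O_z(d(M))$ of them. By (S1), each gives an equation $q_1(s)^aq_2(s)^{-b}=1$. Divide $(a,-b)$ by a power of $p$ to obtain a primitive vector $(a_1,a_2)$.

If $f_1(z)=f_2(z)=\infty$, then by Lemma~\ref{model}(i) we can choose $x$ so that the Tate parameters have the form $q_i=x^{e_i}\cdot(\text{unit})$. The values $q_1(s)$ and $q_2(s)$ are multiplicatively dependent. Comparing absolute values, we see that the unit $q_1^{a_1}q_2^{a_2}$, where $(a_1,a_2)=(e_2,-e_1)/\gcd(e_1,e_2)$, is a root of unity at~$s$. Divide this unit by the Teichm\"uller lift of its residue to obtain~$Q$.

In both cases $Q$ is of type $(1,2)$, by \eqref{eqn:dlogq} and Lemma~\ref{model}(ii).
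\end{proof}

Let $\nu_z\geq1$ be an integer such that every non-zero $\FF_p$-linear combination of $\kappa_1,\dotsc,\kappa_4$ which lies in $\ps kx$ has order less than~$\nu_z$. Suppose that $Q\in1+\fm$ and that $Q'/Q$ reduces to such a combination. Then $Q-1$ has Weierstrass degree at most $\nu_z$. So, for each $\zeta\in\mu_{p^\infty}$,
\begin{equation}\label{eqn:weierstrass}
\#\{t\in\ov F:\abs t<1,\ Q(t)=\zeta\}\leq\nu_z.
\end{equation}

\begin{lemma}\label{ramification}
Suppose that neither pair is supersingular at~$z$. Then $[F(s):F]\leq\nu_z$ for all $s\in\cS_z$.
\end{lemma}

\begin{proof}
By Lemma~\ref{equations}, there are series $Q$ and $Q_*$, of types $(1,2)$ and $(3,4)$, whose values at $s$ lie in $\mu_{p^\infty}$. One of these values is a power of the other, say $Q_*(s)=Q(s)^u$. By Lemma~\ref{model}(ii), the logarithmic derivative of $Q_*Q^{-u}$ is non-zero modulo~$p$. This series takes the value $1$ at every conjugate of $s$ over $F$, so we can apply \eqref{eqn:weierstrass}.
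\end{proof}

\subsection{Finiteness of the reduction}

\begin{proposition}\label{finite-reduction}
The set $\cS_z$ is empty for all but finitely many~$z$.
\end{proposition}

\begin{proof}
Choose a non-empty affine open set $U\subset\ov X$ on which every $E_i$ is an ordinary elliptic curve and every $\lambda_i$ is \'etale. Let $A$ be the ring of functions on the corresponding open subset of the $p$-adic completion of~$\cX$. Shrinking $U$, we may assume that $A$ contains an \'etale coordinate~$x$. The $\kappa_i$ are functions on a connected finite \'etale cover $\tilde U$ of~$U$. By Lemma~\ref{model}(ii), we may also assume that all their non-trivial $\FF_p$-linear combinations are units. We can then take $\nu_z=1$ for all $z\in U(k)$.

Let $\sigma$ be the Frobenius automorphism of~$W$. Since $\lambda_i$ is \'etale, the Frobenius lift in (S3) induces a $\sigma$-semilinear Frobenius lift $\Fr_i\colon A\to A$. Write $\Fr_i(x)=x^p+pc_i$ with $c_i\in A$.

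Let $\tilde z\in\tilde U(k)$ lie above~$z$. Normalise the Serre--Tate parameters at $z$ so that $q_i'/q_i$ reduces to the expansion of $\kappa_i$ at~$\tilde z$. The map $\Fr_i$ extends to the completed local ring, and $\Fr_i(q_i)=q_i^p$. Taking logarithmic derivatives and dividing by $p$, we get the identity
\begin{equation}\label{eqn:derivative}
\kappa_i^p\,(x^{p-1}+c_i')=\kappa_i\qquad\text{on }\tilde U.
\end{equation}

Now let $s\in\cS_z$. By Lemma~\ref{ramification}, $s\in\cX(W)$. As $\mu_{p^\infty}(W)=\{1\}$, Lemma~\ref{equations} gives primitive vectors $(a_1,a_2)$ and $(a_3,a_4)$ such that
\begin{equation}\label{eqn:monomials}
q_1(s)^{a_1}q_2(s)^{a_2}=q_3(s)^{a_3}q_4(s)^{a_4}=1.
\end{equation}
Put $\delta=(\sigma(x(s))-x(s)^p)/p$. Expand $q_i$ in powers of $x-x(s)$, apply $\Fr_i$ and evaluate at~$s$. This gives
\[ q_i(s)^p\equiv\sigma(q_i(s))+p\,\sigma(q_i'(s))\,(c_i(s)-\delta)\pmod{p^2}. \]
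Thus $q_i(s)^p/\sigma(q_i(s))=1+pt_i$, where $t_i\in W$ has residue $\kappa_i(\tilde z)^p(c_i(z)-\bar\delta)$. By \eqref{eqn:monomials}, both of the sums
\[ \sum_{i=1,2}a_i\kappa_i^p(c_i-\bar\delta),\qquad\sum_{i=3,4}a_i\kappa_i^p(c_i-\bar\delta) \]
vanish at~$\tilde z$. Put $\alpha=a_1\kappa_1+a_2\kappa_2$ and $\beta=a_3\kappa_3+a_4\kappa_4$. Eliminating $\bar\delta$, we find that $\tilde z$ is a zero of the function
\[ \Psi=\beta^p\sum_{i=1,2}a_i\kappa_i^pc_i-\alpha^p\sum_{i=3,4}a_i\kappa_i^pc_i \]
on~$\tilde U$. By \eqref{eqn:derivative},
\[ \Psi'=\beta^p(\alpha-\alpha^px^{p-1})-\alpha^p(\beta-\beta^px^{p-1})=\alpha\beta^p-\alpha^p\beta. \]
This is non-zero, because $\alpha$ and $\beta$ are linearly independent over~$\FF_p$. So $\Psi$ has finitely many zeros. It depends only on the $a_i$ modulo $p$, so only finitely many functions $\Psi$ occur.
\end{proof}

\subsection{Ramification when one pair is supersingular}

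The following proposition replaces Lemma~\ref{ramification} when only one of the pairs has Serre--Tate or Tate parameters at~$z$. The idea is that highly ramified points approach the boundary of the residue disc, where the other pair also behaves as if it were ordinary.

\begin{proposition}\label{mixed}
Suppose that $(3,4)$ is supersingular at~$z$. There is a bound, depending only on $z$, for the order of $Q(s)$ whenever $s\in\cS_z$, $Q$ is of type $(1,2)$ and $Q(s)\in\mu_{p^\infty}$. The same holds with the pairs exchanged.
\end{proposition}

\begin{proof}
Suppose that there are $s_n\in\cS_z$ and $Q_n$ of type $(1,2)$ such that the order of $\zeta_n=Q_n(s_n)\in\mu_{p^\infty}$ tends to infinity. We may assume that all the $Q_n'/Q_n$ have the same reduction $\alpha\in\ps kx$. Put $t_n=x(s_n)$. Since $Q_n-1\in\fm$ and $\abs{\zeta_n-1}\to1$, we have $\abs{t_n}\to1$.

\emph{Step 1: nearby conjugates.} Fix $\xi\in\mu_{p^\infty}$. We claim that, for large $n$, the number $t_n$ has a conjugate $t_n+T_n$ over $F$ such that
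\begin{equation}\label{eqn:conjugates}
Q_n(t_n+T_n)=\xi\zeta_n,\qquad\abs{T_n}\to\abs{\xi-1}.
\end{equation}

Choose $j$ so that $p^j$ is at least $\nu_z$ times the order of~$\xi$. Choose $\rho<1$ with $\abs{\xi'-1}<\rho$ for all $\xi'\in\mu_{p^j}$. Let $Z_n$ be the set of $t$ in the open unit disc with $Q_n(t)\in\mu_{p^j}\zeta_n$. As $n\to\infty$, we have $\abs t\to1$ uniformly for $t\in Z_n$. Since $\alpha\neq0$, we also have $\abs{Q_n'(t)}\to1$ uniformly.

So for large $n$, the series $Q_n$ maps the closed disc of radius $\rho$ about any $t\in Z_n$ bijectively onto a disc containing $\mu_{p^j}\zeta_n$, and multiplies distances by $\abs{Q_n'(t)}$. Each of these discs contains a solution of $Q_n=\zeta_n$. By \eqref{eqn:weierstrass}, there are at most $\nu_z$ of them.

The discs are permuted by $\Gal(\ov F/F(\zeta_n^{p^j}))$. For large $n$, the map $g\mapsto g(\zeta_n)/\zeta_n$ is a homomorphism from this group onto $\mu_{p^j}$. The stabiliser of the disc about $t_n$ has index at most $\nu_z$, so its image contains~$\xi$. This proves the claim.

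\emph{Step 2: a bilinear relation.} For $i=3,4$, let $V_i=H^1_{\mathrm{dR}}(E_i/\ps Wx)$. Fix a basis of $V_i$, and let $\omega_i\in V_i$ be the class of~$\omega$. Put
\[ w_i(x,T)=\sum_{m\geq0}\bigl(\nabla_{d/dx}^m\omega_i\bigr)\frac{T^m}{m!}. \]
Then $w_i(t,T)$ is the parallel transport of $\omega_i$ from the fibre at $t+T$ to the fibre at~$t$.

Let $\phi_n\colon E_{3,s_n}\to E_{4,s_n}$ be an isogeny. Its conjugates over $F$ have the same reduction as $\phi_n$, and they preserve the Hodge lines. So by Theorem~\ref{BO}, $\phi_n^*w_4(t_n,T)$ is proportional to $w_3(t_n,T)$ whenever $t_n+T$ is a conjugate of~$t_n$. Hence there is a bilinear form $B_n$ over $\CC_p$ such that
\begin{equation}\label{eqn:bilinear}
B_n\bigl(w_3(t_n,T),w_4(t_n,T)\bigr)=0
\end{equation}
for all these~$T$. Scale $B_n$ so that its largest coefficient in the fixed bases has absolute value~$1$.

\emph{Step 3: passage to a generic disc.} Fix a non-principal ultrafilter on the indices~$n$. Give the ring of bounded sequences $(y_n)$ in $\CC_p$ the seminorm $\lim\abs{y_n}$, the limit being along the ultrafilter. Let $\Omega$ be the quotient by the sequences of seminorm zero. This is a complete algebraically closed valued field (compare \cite[Chapter~3, \S2]{Rob00}). Denote its valuation ring by $\cO_\Omega$ and its residue field by $k'$, and choose an embedding $W(k')\to\cO_\Omega$ which lifts the identity of~$k'$.

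Because $\abs{t_n}\to1$, the homomorphism $\ps Wx\to\cO_\Omega$ given by $y\mapsto(y(t_n))$ is an isometry for the Gauss norm. In particular, it induces an embedding $\ls kx\to k'$. Over $k'$, the curves $E_3$ and $E_4$ have transcendental $j$-invariants, so they are ordinary. For $i=3,4$, let $q$ be the Serre--Tate parameter of $E_i$ over $W(k')$ and put
\[ q_i(T)=\frac{q(\lambda_i(x+T))}{q(\lambda_i(x))}\in1+T\ps{\cO_\Omega}{T}. \]
By \eqref{eqn:dlogq}, the coefficient of $T$ has residue $\kappa_i$, for a suitable choice of~$\kappa_i$. By (S2), there is a basis $\theta_i,\eta_i$ of $V_i\otimes\Omega$ such that
\begin{equation}\label{eqn:generic}
w_i(x,T)=u_i(T)\bigl(\theta_i+\eta_i\log q_i(T)\bigr),\qquad u_i\in\ps{\cO_\Omega}{T}^\times.
\end{equation}

In particular, $w_i(x,T)$ converges for $\abs T<1$ with respect to the Gauss norm. The Gauss norm of a series bounds its value at every $t_n$. So the series $w_i(t_n,T)$ converge uniformly in $n$ on each disc $\abs T\leq\rho<1$, and we may pass to the limit in \eqref{eqn:bilinear}.

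Let $T_\xi\in\Omega$ be the element defined by the sequence $(T_n)$ of Step~1, and put $l_i(\xi)=\log q_i(T_\xi)$. The limit of the $B_n$ is a non-zero bilinear form which does not depend on~$\xi$. By \eqref{eqn:generic}, there are $b_0,b_3,b_4,b\in\Omega$, not all zero, such that
\begin{equation}\label{eqn:logs}
b_0+b_3\,l_3(\xi)+b_4\,l_4(\xi)+b\,l_3(\xi)l_4(\xi)=0\qquad\text{for all }\xi\in\mu_{p^\infty}.
\end{equation}

\emph{Step 4: the contradiction.} Taking $\xi=1$ gives $b_0=0$. Now let $\xi$ have order $p^{j+1}$. By \eqref{eqn:conjugates}, $(\xi-1)/T_\xi$ is a unit with residue~$\alpha$. So $(q_i(T_\xi)-1)/(\xi-1)$ is a unit with residue $r_i=\kappa_i/\alpha$. Since $\alpha$ is an $\FF_p$-linear combination of $\kappa_1$ and $\kappa_2$, Lemma~\ref{model}(ii) shows that $r_3,r_4\notin\FF_p$.

By Lemma~\ref{log}, $\abs{l_3(\xi)}=\abs{l_4(\xi)}=p^{j-1/(p-1)}$. Letting $j\to\infty$ in \eqref{eqn:logs}, we get $b=0$. Hence $l_4(\xi)/l_3(\xi)$ is independent of~$\xi\neq1$. By Lemma~\ref{log} again, its residue is $y^{p^j}$, where
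\[ y=\frac{r_4-r_4^p}{r_3-r_3^p}. \]
Therefore $y\in\FF_p$. It follows that $r_4-yr_3$ is equal to its own $p$-th power. In other words $\kappa_4-y\kappa_3\in\FF_p\alpha$, which contradicts Lemma~\ref{model}(ii).
\end{proof}

\subsection{Proof of Theorem~\ref{local}}

Part (i) follows from Proposition~\ref{finite-reduction}. For (ii), it is then enough to count $\cS_z\cap\cS(M,N)$ for a fixed $z$ at which one of the pairs, say $(1,2)$, is not supersingular.

By Lemma~\ref{equations}, each point of this set satisfies an equation $Q(s)=\zeta$, where $\zeta\in\mu_{p^\infty}$ and $Q$ is one of $O(d(M))$ series. The order of $\zeta$ is bounded. If $(3,4)$ is supersingular at $z$, this is Proposition~\ref{mixed}. Otherwise it follows from Lemma~\ref{ramification}, because $\zeta\in F(s)$. By \eqref{eqn:weierstrass}, each equation has at most $\nu_z$ solutions. \qed

\section{Proof of main theorems}\label{sec:proofs}

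\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{all-curves}]
Let $s\in\Sigma(M,N)$ have degree $D$ over $K$, and suppose that at least $D^\delta$ of its conjugates are not supersingular at~$\iota$. These conjugates lie in $\Sigma(M,N)$. By Theorems \ref{local} and~\ref{global},
\[ D^\delta\ll d(M)+d(N)\ll D^{\delta/2}. \]
So $D$ is bounded, and Lemma~\ref{bounded-degree} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite[Proposition~5.16]{DO}, Conjecture~\ref{ZP} for $C$ follows from the conjecture for the projection of $C$ to its non-constant coordinates. So assume that all coordinates are non-constant. The coordinate projections of $C$ then have finite fibres.

By \cite[Theorem~2]{HP12}, only finitely many points of $C$ lie on special subvarieties of codimension at least $2$ which have a constant CM coordinate. This leaves the points with no CM coordinate which satisfy modular relations in two different pairs of coordinates.

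Suppose that the two pairs share an index. By \cite[Theorem~1.3]{Pap26}, a Hodge generic curve in $Y(1)^3$ over $\Qbar$ has only finitely many points with $\Phi_M(x_1,x_2)=\Phi_N(x_1,x_3)=0$ for some $M$ and~$N$. Apply this to the projection of $C$ to the three coordinates involved.

If the pairs are disjoint, project to the four coordinates involved. By hypothesis, there is a good embedding at which no point of the image curve is supersingular. Theorem~\ref{all-curves}, with $\delta=1$, shows that $\Sigma$ is finite for this curve.
\end{proof}

\subsection{Affine substitutions}

We shall use some classical facts about supersingular $j$-invariants in characteristic~$p$. They all lie in $\FF_{p^2}$, and there are $p/12+O(1)$ of them \cite[V.3, V.4]{Sil09}. By Deuring's class number formula \cite[Theorem~14.18]{Cox}, only $O(p^{1/2}\log p)$ of them lie in~$\FF_p$.

\begin{proof}[Proof of Corollary~\ref{density}]
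Condition (G3) excludes any identical modular relation between two coordinates, because isogenies preserve supersingularity. So a curve in $Y(1)^4$ with a good embedding is Hodge generic. By Theorem~\ref{main}, it is therefore enough to show that, when $n=4$, the curve $C_{a,b}$ avoids the supersingular locus outside a proportion $O(T^{-1/2}(\log T)^3)$ of the pairs $(a,b)$.

For large $T$, choose a prime $p$ between $T/2$ and $T$, and an embedding $\iota\colon\Qbar\to\CC_p$. The curve $X_0$ has a smooth model over $W$ to which the $f_i$ extend as finite morphisms with separable reduction. The points at which some $f_i$ has a pole are $W$-rational and have distinct reductions. We shall impose conditions on $(a,b)$ modulo $p$, so let $(a,b)$ be uniformly distributed in $(\FF_p^\times)^4\times\FF_p^4$. Put $g_i=a_if_i+b_i$.

Consider the zeros of the $g_i$ and the $g_i-1728$ on the special fibre. With probability $1-O(1/p)$, they are simple, pairwise distinct and different from all the poles. Indeed, this excludes $O(1)$ values of each $b_i$ in turn. By Hensel's lemma, (G1) and (G2) then hold for $C_{a,b}$.

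Fix a point $z$ of the special fibre. If $f_i(z)\in\FF_p$, then $g_i(z)$ is uniformly distributed in~$\FF_p$. If $f_i(z)\in k\setminus\FF_p$, then $g_i(z)$ determines $(a_i,b_i)$. In all cases, $g_i(z)$ is supersingular with probability $O(p^{-1/2}\log p)$, and these events are independent for different~$i$.

To check (G3), fix $(a_i,b_i)$. Choose a point at which all the $f_j$ are finite and unramified, and at which $g_i$ takes a supersingular value other than $0$ and $1728$. With probability $1-O(p^{-1/2}\log p)$, none of the other $g_j$ is supersingular, $0$ or $1728$ at this point.

Finally, fix $(a_1,b_1)$. There are $O(p)$ points at which $g_1$ is supersingular. The probability that $g_2$, $g_3$ and $g_4$ are all supersingular at one of them is $O(p\cdot p^{-3/2}(\log p)^3)$. Each residue class modulo $p$ contains $O(1)$ of the integral pairs $(a,b)$, and a proportion $O(1/p)$ of the pairs have some $a_i$ divisible by~$p$. The corollary follows.
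\end{proof}

\subsection{Fields of definition}

\begin{proof}[Proof of Corollary~\ref{field}]
Let $C\subset Y(1)^4$ be Hodge generic and not definable over a tower of quadratic extensions. By Theorem~\ref{main}, it is enough to show that $C$ avoids the supersingular locus. The condition is empty if some coordinate is constant, so assume that none is.

Let $Z$ be the finite set of points at which $C$ meets one of its other Galois conjugates. Let $L/\QQ$ be a finite Galois extension over which $C$ and the points of $Z$ are defined. Choose it so that it also contains the imaginary quadratic field attached to each CM coordinate of a point of~$Z$.

By hypothesis, the action of $\Gal(L/\QQ)$ on the conjugates of $C$ does not factor through a $2$-group. So some element of odd order moves a conjugate of~$C$. Conjugating this element, we obtain $g\in\Gal(L/\QQ)$ of odd order with $gC\neq C$. Then also $g^2C\neq C$. By the Chebotarev density theorem, there is a set of primes $p$ of positive density for which some embedding $\iota\colon\Qbar\to\CC_p$ induces a prime of $L$ with Frobenius element~$g$. For large $p$, this embedding is good by Lemma~\ref{almost-all-good}.

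Suppose that the reduction of $C$ at $\iota$ has a point with four supersingular coordinates. This point is $\FF_{p^2}$-rational, so it also lies on the reduction of $g^2C$. For large $p$, it is therefore the reduction of a point $y\in Z$. Moreover $g^2y$ and $y$ have the same reduction, so $g^2y=y$ if $p$ is large. Since $g$ has odd order, $gy=y$. Thus $\iota$ induces a prime of $\QQ(y_1)$ of degree one at which the first coordinate $y_1$ is supersingular.

If $y_1$ is a CM $j$-invariant, then $p$ splits in its imaginary quadratic field, because $g$ has odd order. The reduction of $y_1$ is then ordinary, a contradiction. So $y_1$ is not CM, and by a theorem of Serre \cite[IV.2.2]{Ser68} its supersingular primes have density zero. Since $Z$ is finite, some of our primes $p$ avoid all of these sets. For such $p$, the reduction of $C$ has no point with four supersingular coordinates.
\end{proof}

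\begin{thebibliography}{EHK12}

\bibitem[AEF]{AEF} V.~Aslanyan, S.~Eterovi\'c and G.~Fowler, \emph{Modular Zilber--Pink for geometrically generic varieties}, arXiv:2509.03160.

\bibitem[And92]{And92} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[BO83]{BO83} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology.~I}, Invent. Math. \textbf{72} (1983), 159--199.

\bibitem[BP09]{BP09} A.~Buium and B.~Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, II: local results}, Compos. Math. \textbf{145} (2009), 566--602.

\bibitem[BP11]{BP11} Yu.~Bilu and P.~Parent, \emph{Runge's method and modular curves}, Int. Math. Res. Not. (2011), 1997--2027.

\bibitem[Bui96]{Bui96} A.~Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996), 349--367.

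\bibitem[Col87]{Col87} R.~Coleman, \emph{Ramified torsion points on curves}, Duke Math. J. \textbf{54} (1987), 615--640.

\bibitem[Cox]{Cox} D.~Cox, \emph{Primes of the form $x^2+ny^2$}, 2nd ed., Wiley, 2013.

\bibitem[CT13]{CT13} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations,~II}, Duke Math. J. \textbf{162} (2013), 2301--2344.

\bibitem[DGS94]{DGS94} B.~Dwork, G.~Gerotto and F.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Stud. 133, Princeton University Press, 1994.

\bibitem[DO]{DO} C.~Daw and M.~Orr, \emph{Zilber--Pink in a product of modular curves assuming multiplicative degeneration}, arXiv:2208.06338.

\bibitem[DOP]{DOP} C.~Daw, M.~Orr and G.~Papas, \emph{Some new cases of Zilber--Pink in $Y(1)^3$}, arXiv:2510.09603.

\bibitem[DP26]{DP26} N.~Dogra and S.~Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

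\bibitem[EHK12]{EHK12} J.~Ellenberg, C.~Hall and E.~Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. \textbf{161} (2012), 1233--1275.

\bibitem[GR14]{GR14} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014), 343--403.

\bibitem[HP12]{HP12} P.~Habegger and J.~Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. \textbf{148} (2012), 1--27.

\bibitem[Kat81]{Kat81} N.~Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981, 138--202.

\bibitem[Ogu84]{Ogu84} A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology. II. Convergent isocrystals}, Duke Math. J. \textbf{51} (1984), 765--850.

\bibitem[Pap24]{Pap24} G.~Papas, \emph{Zilber--Pink in $Y(1)^n$: beyond multiplicative degeneration}, preprint, 2024.

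\bibitem[Pap26]{Pap26} G.~Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[Paz19]{Paz19} F.~Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory \textbf{15} (2019), 569--584.

\bibitem[Pil17]{Pil17} J.~Pila, \emph{On a modular Fermat equation}, Comment. Math. Helv. \textbf{92} (2017), 85--103.

\bibitem[Ray83]{Ray83} M.~Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. \textbf{71} (1983), 207--233.

\bibitem[Rob00]{Rob00} A.~Robert, \emph{A course in $p$-adic analysis}, Grad. Texts in Math. 198, Springer, 2000.

\bibitem[Ser68]{Ser68} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sil86]{Sil86} J.~Silverman, \emph{Heights and elliptic curves}, in Arithmetic geometry, Springer, 1986, 253--265.

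\bibitem[Sil09]{Sil09} J.~Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Grad. Texts in Math. 106, Springer, 2009.

\end{thebibliography}

\end{document}
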